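\documentclass[12pt]{article}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{geometry}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\E}{{\bf E}(n)}
\newcommand{\D}{{\bf D}}
\newcommand{\PP}{{\bf P}}
\newcommand{\LL}{{\bf L}}
\newcommand{\C}{{\mathcal C}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\one}{{\bf 1}}
\newcommand{\sub}{\subseteq}
\newcommand{\cl}{{\rm cl}}
\newcommand{\dom}{{\rm dom}}
\newcommand{\epi}{{\rm epi}}
\newcommand{\spt}{{\rm spt}}

\begin{document}

\title{Simple valuations\\ and dissections with curved cuts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
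We study dissections in $\R^n$ whose pieces may be curved: semialgebraic, subanalytic or, more generally, definable in an o-minimal structure. We prove, in every dimension, that two polytopes which can be dissected into congruent pieces of this kind can also be dissected into congruent polytopes. In particular Hilbert's third problem keeps its negative answer for curved cuts. Every invariant simple valuation on polytopes, however irregular, extends to an invariant simple valuation on definable sets. We obtain the corresponding extension theorem for convex functions, and the dissection theorem in hyperbolic space.
\end{abstract}

\tableofcontents

\section{Introduction}

The purpose of this article is to find out whether curved sets and functions impose on an invariant simple valuation any algebraic relation which is not already imposed by polytopes.

\medskip

Let $\mathcal F$ be a family of subsets of $\R^n$. A map $\sigma$ from $\mathcal F$ to an abelian group is a {\em valuation} if $\sigma(\emptyset)=0$ and
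$$
\sigma(K\cup L)+\sigma(K\cap L)=\sigma(K)+\sigma(L)
$$
whenever the four sets belong to $\mathcal F$. It is {\em simple} if it vanishes on sets without interior points. The basic result on such maps is the following (see \cite{Hadwiger}, \cite[Chapter 6]{Schneider}).

\begin{theorem}[{\bf Hadwiger}]
A real-valued simple valuation on convex bodies which is rigid motion invariant, and either continuous or monotone, is a constant multiple of the volume.
\end{theorem}

Knoerr \cite{Knoerr} has recently shown that the same conclusion holds for measurable valuations defined only on polytopes. There is a parallel theory for functions, where maximum and minimum take the place of intersection and union. Cavallina and Colesanti \cite{CC} proved that a simple, rigid motion invariant valuation on coercive convex functions, which is monotone and continuous along decreasing sequences, has the form $u\mapsto\int f(u(x))\,dx$, and they asked what can be said without monotonicity. Classifications of continuous valuations were obtained by Baryshnikov, Ghrist and Wright \cite{BGW} for definable functions, and by Colesanti, Ludwig and Mussnig \cite{CLM} for convex functions.

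In the arguments of \cite{Hadwiger} and \cite{CC} one first dissects polytopes, and then uses the regularity assumption to pass between polytopes and curved objects. If that assumption is dropped, many more valuations appear on polytopes. The best known is the Dehn invariant of a polytope $P\subset\R^3$,
\begin{equation}\label{dehn}
\Delta(P)=\sum_{e}\ell(e)\otimes\theta(e)\ \in\ \R\otimes_{\Z}(\R/\pi\Z),
\end{equation}
where $\ell(e)$ and $\theta(e)$ are the length and the dihedral angle of the edge $e$. It shows that a cube cannot be cut into polytopes and reassembled as a regular tetrahedron, which is Dehn's solution \cite{Dehn} of Hilbert's third problem. The theory which grew out of this example is presented in \cite{Sah} and \cite{Dupont-book}.

\medskip

Does this obstruction survive when the cuts are allowed to be curved? Some restriction on the pieces is certainly needed. By Laczkovich \cite{Laczkovich}, any two polytopes of equal positive volume are equidecomposable by translations, and by M\'ath\'e, Noel and Pikhurko \cite{MNP} the pieces can be taken Jordan measurable. In the plane, dissections along Jordan curves were studied by Dubins, Hirsch and Karush \cite{DHK}. In space one might try to apply formula \eqref{dehn} to the straight edges of a curved solid. This does not work: as we show in section \ref{sec example}, the resulting quantity is changed by a dissection into three pieces with piecewise analytic boundaries.

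We take as pieces the bounded sets which are {\em definable} in a fixed o-minimal structure on the real field. The main examples are the bounded semialgebraic sets and the bounded subanalytic sets. Let $G$ be a group of rigid motions. Two sets $P$ and $Q$ are {\em $G$-equidecomposable} with pieces $A_1,\dots,A_m$ if there exist $g_1,\dots,g_m\in G$ such that
$$
P=A_1\cup\dots\cup A_m,\qquad Q=g_1A_1\cup\dots\cup g_mA_m,
$$
and in both unions the pairwise intersections have empty interior. By a {\em polyhedron} we mean a finite union of $n$-dimensional convex polytopes. Our first result, proven in section \ref{sec ext I}, is the following.

\begin{theorem}\label{thm dissection}
Let $G$ be a group of rigid motions of $\R^n$ containing the translations. If two polyhedra are $G$-equidecomposable with definable pieces, then they are $G$-equidecomposable with polytopal pieces.
\end{theorem}

In particular a cube and a regular tetrahedron are not equidecomposable with semialgebraic or subanalytic pieces. As far as we know, this case is already new. In terms of valuations we have a statement for arbitrary groups.

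\begin{theorem}\label{thm extension}
Let $G$ be any group of rigid motions of $\R^n$. Every $G$-invariant simple valuation on convex polytopes, with values in a divisible abelian group (for instance $\R$), extends to a $G$-invariant simple valuation on bounded definable sets.
\end{theorem}

Both theorems come from a single construction. Let $\D$ be the abelian group generated by the characteristic functions $\one_A$ of bounded definable sets, where functions which agree almost everywhere are identified. Let $\PP$ be the subgroup generated by the characteristic functions of polytopes.

\begin{theorem}\label{thm straightening}
Let $A_1,\dots,A_m$ be bounded definable subsets of $\R^n$, and let ${\bf M}\sub\D$ be generated by $\PP$ and by the functions $\one_{gA_i}$, where $g$ ranges over all rigid motions. Then there exists a homomorphism $\rho\,:\,{\bf M}\to\PP$ which commutes with every rigid motion and is the identity on $\PP$. In the semialgebraic case there exists one such homomorphism defined on the whole of $\D$.
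\end{theorem}

The map $\rho$ cannot be obtained by approximating curved sets with polytopes. Indeed for $n\ge2$ it must send a ball to $0$, the only element of $\PP$ which is invariant under all rotations about its centre.

The idea of the proof is as follows. We cut every $k$-dimensional face of the sets $A_i$ into finitely many parts, and we attach to each part an affine subspace of dimension at most $k$, its {\em label}, in such a way that overlapping copies of two parts always carry the same label. For example, a circular arc is labelled by its centre and a piece of a helicoid by its axis. This is the step where o-minimality matters. Taking boundaries repeatedly, we turn a solid into a formal sum of sequences of labels. For a polytope these sequences are flags of affine subspaces, and their sum determines the polytope. For a curved solid they are not flags, but they can be replaced by sums of flags in an equivariant way: the bound on the dimension of the labels is exactly what makes the obstructions vanish. No knowledge of the invariants of polytopes is used.

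Three of the tools are classical: Dupont's description of $\PP$ by means of flags \cite{Dupont}, the construction of equivariant maps through fixed point sets \cite{Bredon}, and the existence of a flat orbit for a connected group of motions (see \cite{DiScala}). We include the short proofs of what we need from them.

\medskip

In section \ref{sec ext II} we return to the space considered in \cite{CC},
$$
\C^n=\{u\,:\,\R^n\to\R\cup\{\infty\}\ \mbox{convex, lower semi-continuous and coercive}\}.
$$
Let $\C^n_{\rm def}$ be formed by those $u\in\C^n$ which have a definable epigraph and are bounded on $\dom(u)=\{u<\infty\}$. Let $\C^n_{\rm pl}\sub\C^n_{\rm def}$ be formed by those whose domain is a (possibly empty) polytope, on which they are piecewise affine.

\begin{theorem}\label{thm functions}
Every real-valued, simple and rigid motion invariant valuation on $\C^n_{\rm pl}$ extends to a valuation on $\C^n_{\rm def}$ with the same properties.
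\end{theorem}

Thus, when no regularity is assumed, curved definable convex functions put no further restriction on the values of a simple valuation on piecewise affine ones. In section \ref{sec hyperbolic} we prove the analogue of Theorem \ref{thm dissection} in hyperbolic space. We do not settle the spherical case, and we do not know whether Theorem \ref{thm extension} holds with arbitrary convex bodies in place of definable sets.

\section{Preliminaries}

We denote by $\E$ the group of all rigid motions of $\R^n$, reflections included, and by $e$ its identity. A {\em flat} is a non-empty affine subspace. It is {\em proper} if it is not $\R^n$, and its {\em direction} is the parallel linear subspace. A non-empty finite set of flats with the same direction $D$ is a finite subset of $\R^n/D$. It therefore has a {\em barycentre}, which is a flat with direction $D$, and this construction commutes with rigid motions.

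\subsection{Polytopes}\label{subsec polytopes}

Every valuation on convex polytopes satisfies the inclusion-exclusion principle and extends linearly to their characteristic functions \cite[Section 6.2]{Schneider}. Hence simple valuations on convex polytopes are the same thing as homomorphisms defined on $\PP$. We will also use the following classical criterion, due to Hadwiger and Zylev (see \cite[Chapter 1]{Sah}).

\begin{theorem}\label{Zylev}
Let $G\sub\E$ be a group containing the translations and let $P,Q$ be polyhedra. If $\one_Q-\one_P=\sum_i(g_ip_i-p_i)$ for finitely many $g_i\in G$ and $p_i\in\PP$, then $P$ and $Q$ are $G$-equidecomposable with polytopal pieces.
\end{theorem}

\subsection{Definable sets}

For o-minimal structures we refer to \cite{vdD} and \cite{DM}. Semialgebraic sets, and in particular $\E$, are definable. So is every set described from definable sets by a first order formula. We will use the following standard facts, in which all sets are definable.

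\begin{itemize}
\item[(D1)] A set has finitely many connected components, and they are definable.
\item[(D2)] If $\dim X=k$, the points near which $X$ is a $k$-dimensional $C^2$ submanifold form a definable set, whose complement in $X$ has dimension less than $k$.
\item[(D3)] If $Y\sub X$, the points of $Y$ which are not interior to $Y$ relative to $X$ form a set of dimension less than $\dim X$.
\item[(D4)] If $Z\sub X\times Y$, the dimension of the fibre $Z_x$ is a definable function of $x$. If it equals $d$ for every $x\in X$, then $\dim Z=\dim X+d$.
\item[(D5)] A compact set has a definable triangulation, compatible with any given finite family of subsets.
\end{itemize}

\subsection{Definable chains}

For $0\le k\le n$, the group $\D_k$ of {\em definable $k$-chains} is the direct limit of the singular homology groups $H_k(X,Y;\Z)$, taken over all compact definable sets $Y\sub X\subset\R^n$ with $\dim X\le k$ and $\dim Y<k$ (compare \cite[Section 9.2]{KS}). By (D5), a chain is an integer combination of oriented $k$-simplices of a definable triangulation. It is determined by its oriented multiplicity outside any definable set of dimension less than $k$.

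Every $c\in\D_k$ has a compact definable support $\spt(c)$, and a restriction $c|_A$ to any definable set $A$. The restriction is additive in $c$ and in $A$, and it does not change when $A$ is modified by a set of dimension less than $k$.

The connecting homomorphisms give the boundary operator $\partial\,:\,\D_k\to\D_{k-1}$. We set $\D_{-1}=\Z$, and we let $\partial\,:\,\D_0\to\Z$ be the sum of the coefficients. Then $\partial\partial=0$, and $\partial$ commutes with $\E$.

An affine simplex $[x_0,\dots,x_k]$ defines a $k$-chain, which is zero if the simplex is degenerate, and its boundary is given by the usual alternating sum. These chains generate the subgroup $\PP_k$ of {\em polyhedral chains}. Note that a non-zero polyhedral $k$-chain contained in a $k$-dimensional flat has non-zero boundary.

The standard orientation of $\R^n$ identifies $\D_n$ with $\D$ and $\PP_n$ with $\PP$. The action of a motion on $n$-chains differs from its action on functions only by a sign, depending on the motion. Hence a homomorphism which is equivariant for one action is equivariant for the other.

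\section{Labelled chains}\label{sec labels}

\begin{definition}{\bf (Coherent families).}\label{coherent}
Let $0\le k\le n-1$. A {\em labelled $k$-chain} is a pair $(c,F)$, where $c\in\D_k$ and $F$ is a flat with $\dim F\le k$. A family ${\mathcal L}_k$ of labelled $k$-chains is {\em coherent} if:
\begin{itemize}
\item[{\it i)}] $(gc,gF)\in{\mathcal L}_k$ for every $(c,F)\in{\mathcal L}_k$ and $g\in\E$;
\item[{\it ii)}] $(c,F)\in{\mathcal L}_k$ whenever $\dim F=k$ and $c$ is a polyhedral $k$-chain contained in $F$;
\item[{\it iii)}] if $(c,F),(c',F')\in{\mathcal L}_k$ and $\dim(\spt(c)\cap\spt(c'))=k$, then $F=F'$.
\end{itemize}
\end{definition}

The label is not required to contain, or even to meet, the chain. Given a coherent family, let $\LL_k(F)$ be the group generated by the chains with label $F$, and let $\LL_k\sub\D_k$ be the sum of these groups. This sum is direct. Indeed, assume that $\sum_Fc_F=0$ with $c_F\in\LL_k(F)$. By {\it iii)} the supports of different terms meet in dimension less than $k$, so restricting to $\spt(c_F)$ we get $c_F=0$. We write $c=\sum_Fc_F$ for the decomposition of $c\in\LL_k$.

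\begin{definition}{\bf (Labellings).}
A {\em labelling} is a sequence of coherent families ${\mathcal L}_0,\dots,{\mathcal L}_{n-1}$ such that $\partial\LL_k\sub\LL_{k-1}$ for $1\le k\le n-1$. We then set $\LL_{-1}=\Z$ and
$$
\LL_n=\{f\in\D_n\,:\,\partial f\in\LL_{n-1}\}.
$$
\end{definition}

The group $\LL_n$ is invariant under $\E$ and contains $\PP_n$. The pairs in {\it ii)} form by themselves a labelling, which is contained in every other.

\subsection{The flag map}

We introduce two simplicial complexes. A vertex of $J$ is a pair $(k,F)$, where $0\le k\le n-1$ and $F$ is a flat with $\dim F\le k$; we call $k$ its {\em type}. A $j$-simplex of $J$ is a sequence
\begin{equation}\label{simplex}
s=\bigl((k_0,F_0),\dots,(k_j,F_j)\bigr),\qquad k_0>k_1>\dots>k_j.
\end{equation}
The subcomplex $T=T(\R^n)$ consists of the {\em flags}, that is, of the simplices such that $\dim F_i=k_i$ for every $i$ and $F_0\supset\dots\supset F_j$. We identify the vertices of $T$ with the proper flats.

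We denote by $C_*(J)$ and $C_*(T)$ the augmented simplicial chain complexes, so that $C_{-1}=\Z$ is generated by the empty sequence. Homology is always reduced. If $v$ is a vertex and $a$ is a chain involving only smaller types, $v*a$ is obtained by writing $v$ in front of each simplex of $a$. Then
\begin{equation}\label{cone}
\partial(v*a)=a-v*\partial a.
\end{equation}

Given a labelling, we define the {\em flag map} $z\,:\,\LL_k\to C_k(J)$, for $-1\le k\le n-1$, by induction. It is the identity for $k=-1$, and
\begin{equation}\label{flag map}
z(c)=\sum_F\,(k,F)*z(\partial c_F),\qquad c\in\LL_k.
\end{equation}
By induction $z(c)$ involves only types which are at most $k$, so this formula makes sense.

\begin{proposition}\label{prop flag map}
The map $z$ is a homomorphism which commutes with $\partial$ and with $\E$. It maps $\PP_k$ injectively into $C_k(T)$, and on $\PP_k$ it does not depend on the labelling.
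\end{proposition}

\begin{proof}
Additivity and equivariance follow from the uniqueness of the decomposition $c=\sum c_F$. By \eqref{cone} and induction,
$$
\partial z(c)=\sum_F z(\partial c_F)-\sum_F(k,F)*z(\partial\partial c_F)=z(\partial c).
$$
If $c$ is polyhedral, then $c_F$ is the part of $c$ lying in the $k$-dimensional flat $F$, and $\partial c_F$ is a polyhedral chain in $F$. By induction $z(c)$ is a combination of flags, which is the same for all labellings. If $c\ne0$, then $c_F\ne0$ for some $F$. Hence $\partial c_F\ne0$ and, by induction, $z(\partial c_F)\neq0$. Different terms of \eqref{flag map} involve different simplices, so $z(c)\ne0$.
\end{proof}

\section{Invariant flats}\label{sec flats}

For a subgroup $H$ of $\E$, we denote by $\M(H)$ the set of the $H$-invariant flats which are minimal with respect to inclusion. It is not empty, as $\R^n$ is invariant.

\begin{lemma}\label{minimal flats}
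All the flats in $\M(H)$ have the same direction $D$, and their union $A$ is an invariant flat. Every invariant flat contains an element of $\M(H)$.
\end{lemma}

\begin{proof}
Fix $F\in\M(H)$, with direction $D$, and let $F'$ be an invariant flat. The squared distance from $F'$ is a non-negative quadratic function on $F$. The points where it attains its minimum form an invariant flat, which must be $F$. Hence $D$ is contained in the direction of $F'$, and the orthogonal projection of $F$ onto $F'$ is an invariant translate of $F$.

We have shown that every invariant flat contains an invariant translate of $F$. Consequently $\M(H)$ is the set of all invariant translates of $F$. These are the fixed points of the affine action of $H$ on $\R^n/D$, and so their union is a flat.
\end{proof}

We regard the Lie algebra of $\E$ as the algebra of the vector fields $X(x)=Sx+b$, with $S$ skew-symmetric. For a subalgebra $\h$ we set $\h(x)=\{X(x)\,:\,X\in\h\}$.

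\begin{lemma}\label{flat orbit}
Let $H$ be a connected, not necessarily closed, Lie subgroup of $\E$ with Lie algebra $\h$. Then $\dim F\le\dim\h(x)$ for every $F\in\M(H)$ and every $x\in\R^n$.
\end{lemma}

\begin{proof}
The orthogonal projection $\pi$ onto $F$ commutes with $H$, so that $\dim\h(\pi x)\le\dim\h(x)$. Restricting the fields to $F$, it is then enough to prove the following statement: if a Lie algebra $\h$ of such fields on $\R^m$ has no proper invariant flat, then $\h(x)=\R^m$ for every $x$. We argue by induction on $m$, the case $m=0$ being trivial.

Let $m\ge1$ and let $V\sub\R^m$ be the space of the constant fields in $\h$. Assume first that $V=\{0\}$. Then $\h$ embeds in the algebra of skew-symmetric matrices, and hence it is the direct sum of its centre and of a semisimple algebra. If $X\ne0$ is central, then $X$ is not constant, and the points where $|X|$ is minimal form a proper invariant flat. If the centre is trivial, Whitehead's first lemma shows that the cocycle $X\mapsto X(0)$ is a coboundary, which means that the fields have a common zero. Both cases contradict the assumption.

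Therefore $V\ne\{0\}$. As $V$ is an ideal, it is preserved by the linear parts of the fields, and these descend to the Euclidean space $\R^m/V$. They have no proper invariant flat there, so $\h(x)+V=\R^m$ by induction. Since $V\sub\h(x)$, the proof is complete.
\end{proof}

\section{The complex of flags}\label{sec complex}

The next proposition is known, see \cite{Dupont} and \cite[Chapter 3]{Dupont-book}.

\begin{proposition}\label{homology of T}
We have $H_j(T(\R^n))=0$ for $-1\le j\le n-2$. Moreover $z\partial$ is an equivariant isomorphism of $\PP_n$ onto the group of $(n-1)$-cycles of $T$.
\end{proposition}

\begin{proof}
Choose a point $x_F$ in every proper flat $F$, and define a chain map $\omega\,:\,C_j(T)\to\PP_j$ by
$$
\omega(F_0,\dots,F_j)=[x_{F_0},\dots,x_{F_j}].
$$
For a flag $s=(F_0,\dots,F_j)$, both $s$ and $z\omega(s)$ lie in the subcomplex formed by the flats contained in $F_0$. This subcomplex is a cone with apex $F_0$, hence acyclic, and it contains the subcomplexes associated with the faces of $s$. By the acyclic carrier theorem \cite[Section 13]{Munkres}, $z\omega$ is chain homotopic to the identity.

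Let $\zeta$ be a $j$-cycle of $T$. Joining the simplices of $\omega(\zeta)$ to the origin, we get $b\in\PP_{j+1}$ with $\partial b=\omega(\zeta)$. Thus $\zeta$ is homologous to $z(\partial b)$. If $j\le n-2$, then $z(\partial b)=\partial z(b)$, and $\zeta$ is a boundary. If $j=n-1$, then $\zeta=z(\partial b)$, because $T$ has no $n$-simplices. Finally $z\partial$ is injective and equivariant by Proposition \ref{prop flag map}.
\end{proof}

For a subgroup $H$ of $\E$, let $T^H$ be the subcomplex of the flags whose members are all $H$-invariant.

\begin{lemma}\label{fixed complex}
If $H$ has an invariant flat of dimension at most $d$, where $d\le n-1$, then $H_j(T^H)=0$ for $-1\le j\le n-d-2$.
\end{lemma}

\begin{proof}
Let $D$ and $A$ be as in Lemma \ref{minimal flats}; then $\dim D\le d$.

Assume that $A\ne\R^n$. For every vertex $F$ of $T^H$ the set $F\cap A$ is non-empty, and so it is again a vertex of $T^H$. The maps $F\mapsto F$, $F\mapsto F\cap A$ and $F\mapsto A$ preserve inclusions, and $F\supseteq F\cap A\sub A$. Comparable order preserving maps are homotopic \cite[Section 1]{Quillen}, hence $T^H$ is contractible.

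Assume now that $A=\R^n$. Then all the translates of $D$ are invariant, and the invariant flats are exactly those whose direction contains $D$. Thus $T^H$ is isomorphic to $T(\R^n/D)$, and Proposition \ref{homology of T} applies.
\end{proof}

We can now replace arbitrary sequences of labels by combinations of flags.

\begin{proposition}\label{retraction}
There exists a chain map $\psi\,:\,C_*(J)\to C_*(T)$ which commutes with $\E$ and is the identity on $C_*(T)$.
\end{proposition}

\begin{proof}
For a simplex $s$ as in \eqref{simplex}, let $H(s)$ be its stabilizer. Motions preserve types, so $H(s)$ leaves each $F_i$ invariant. We define $\psi$ by induction on $j$, with the additional requirement
\begin{equation}\label{carrier}
\psi(s)\in C_j\bigl(T^{H(s)}\bigr).
\end{equation}
In degree $-1$ it is the identity. Let $j\ge0$, and choose one $j$-simplex $s$ in every orbit of $\E$. If $s\in T$ we set $\psi(s)=s$.

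Let $s\notin T$. For every face $t$ of $s$ we have $H(s)\sub H(t)$, and then $T^{H(t)}\sub T^{H(s)}$. Hence $\psi(\partial s)$ is a $(j-1)$-cycle of $T^{H(s)}$. The types in \eqref{simplex} are distinct and smaller than $n$, so that
$$
\dim F_j\le k_j\le n-1-j.
$$
Lemma \ref{fixed complex}, with $d=n-1-j$, gives $H_{j-1}(T^{H(s)})=0$. We can therefore choose $\psi(s)$ satisfying \eqref{carrier} and $\partial\psi(s)=\psi(\partial s)$.

In both cases $\psi(s)$ is fixed by $H(s)$. Thus the formula $\psi(gs)=g\psi(s)$ defines $\psi$ on the orbit of $s$ without ambiguity, and all the required properties hold there.
\end{proof}

\section{Existence of labellings}\label{sec existence}

\subsection{Local symmetries of a definable manifold}

\begin{proposition}\label{label map}
Let $M\subset\R^n$ be a definable $C^2$ submanifold of dimension $k$, with $1\le k\le n-1$, and let
$$
R=\{(g,x)\in\E\times M\,:\,\mbox{$gM$ and $M$ coincide in a neighbourhood of $gx$}\}.
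$$
Then there exist a definable set $M'\sub M$ with $\dim(M\setminus M')<k$, and a map $\lambda$ from $M'$ to the flats of dimension at most $k$, such that:
\begin{itemize}
\item[{\it a)}] $\lambda$ takes finitely many values, each on a definable set;
\item[{\it b)}] if $x\in M'$ and $(g,x)\in R$, then $gx\in M'$ and $\lambda(gx)=g\lambda(x)$;
\item[{\it c)}] if $M$ coincides with a flat $L$ near $x\in M'$, then $\lambda(x)=L$.
\end{itemize}
\end{proposition}

\begin{proof}
The set $R$ is definable, and for every $g$ the set $\{x\,:\,(g,x)\in R\}$ is open in $M$. We write $R_x=\{g\,:\,(g,x)\in R\}$. Clearly $e\in R_x$. Local coincidences can be composed and inverted, so that
\begin{equation}\label{right}
R_{gx}=R_x\,g^{-1}\qquad\forall\,(g,x)\in R.
\end{equation}
Moreover, if $(g,x)\in R$, then for all $(h,y)$ in a neighbourhood of $(e,x)$ in $\E\times M$
\begin{equation}\label{left}
(h,y)\in R\quad\Longleftrightarrow\quad(gh,y)\in R.
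\end{equation}
Indeed, when $hy$ is close to $x$, the sets $gM$ and $M$ coincide near $ghy$. Hence $hM=M$ near $hy$ if and only if $ghM=M$ near $ghy$.

\bigskip

\noindent{\bf Claim 1.} {\em For every $x\in M$ the set $R_x$ is a $C^2$ submanifold of $\E$, and its tangent space $\h_x$ at $e$ is a Lie algebra. The connected Lie subgroup $H_x$ with Lie algebra $\h_x$ contains a neighbourhood of $e$ in $R_x$. The flats in $\M_x:=\M(H_x)$ have dimension at most $k$, and $\M_{gx}=g\M_x$ for $(g,x)\in R$.}

\medskip

By \eqref{left}, the germ of $R_x$ at any of its points $g$ is the left translate by $g$ of its germ at $e$. By (D2), one of these germs is a $C^2$ submanifold. Hence all of them are, and the tangent space of $R_x$ at $g$ is $g\h_x$. The left invariant vector fields generated by $\h_x$ are then tangent to $R_x$, and so are their brackets. Thus $\h_x$ is a subalgebra and $R_x$ is an integral manifold of the corresponding distribution, so that near $e$ it is contained in $H_x$.

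Since $gx\in M$ for all $g\in R_x$, the space $\h_x(x)$ is tangent to $M$. The bound on the dimension follows from Lemma \ref{flat orbit}. Finally \eqref{right} gives $\h_{gx}=g\h_xg^{-1}$, which implies the last assertion.

\bigskip

We call $x\in M$ {\em regular} if there exists a neighbourhood $W$ of $e$ such that $R_y\cap W=R_x\cap W$ for all $y\in M$ close to $x$. The set $M'$ of regular points is definable and open in $M$. On this set $\h_x$, and hence $\M_x$, is locally constant.

\bigskip

\noindent{\bf Claim 2.} {\em If $x\in M'$ and $(g,x)\in R$, then $gx\in M'$. Moreover $\dim(M\setminus M')<k$.}

\medskip

For $y$ close to $x$ we have $(g,y)\in R$. By \eqref{right} and \eqref{left}, if $W$ is small,
$$
R_{gy}\cap gWg^{-1}=g\,(R_y\cap W)\,g^{-1}.
$$
The right-hand side does not depend on $y$, and the points $gy$ fill a neighbourhood of $gx$ in $M$. Hence $gx$ is regular.

Assume by contradiction that $\dim(M\setminus M')=k$. By (D3) and (D4), $M\setminus M'$ contains a non-empty definable set $U$, open in $M$, on which $\dim R_x$ has a constant value $d$. Then $R_U=R\cap(\E\times U)$ has dimension $d+k$. Let $N$ be its projection onto $\E$. The fibres of this projection are non-empty open subsets of $U$, so $\dim N=d$.

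The sets $R_U\sub N\times U$ thus have the same dimension. By (D3) there exists $(g,x)\in R_U$ near which $R$ coincides with the product $N\times U$. By \eqref{left}, $R$ is a product also near $(e,x)$. This says that $x$ is regular, a contradiction.

\bigskip

Let $M_1,\dots,M_r$ be the connected components of $M'$. On each $M_i$ the set $\M_x$ is constant, and we choose a flat $F_i$ in it.

\bigskip

\noindent{\bf Claim 3.} {\em The map $(g,x)\mapsto gF_i$ takes finitely many values on $R\cap(\E\times M_i)$, each on a definable set.}

\medskip

By \eqref{left} and the regularity of $x$, every point of $R$ near $(g,x)$ has the form $(gh,y)$ with $h\in R_x$ close to $e$. By Claim 1, $h\in H_x$, and so $ghF_i=gF_i$. The map is therefore locally constant, and the claim follows from (D1).

\bigskip

For $y\in M'$ we set
$$
\Phi(y)=\{gF_i\,:\,1\le i\le r,\ x\in M_i,\ (g,x)\in R,\ gx=y\}.
$$
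This set is non-empty, as we may take $g=e$, and it is contained in $\M_y$ by Claim 1. By Claim 3 it is finite, and $\Phi$ takes finitely many values, each on a definable set. Composing local coincidences we get $\Phi(gy)=g\Phi(y)$ for $(g,y)\in R$.

By Lemma \ref{minimal flats} the flats in $\Phi(y)$ have the same direction. We define $\lambda(y)$ as their barycentre; then {\it a)} and {\it b)} hold.

To obtain {\it c)}, we redefine $\lambda(x)=L$ at those $x\in M'$ near which $M$ coincides with a flat $L$. These points form a definable set which is preserved by local coincidences, and $L$ is locally constant on it. Hence {\it a)} and {\it b)} remain true.
\end{proof}

\subsection{Labelling finitely many chains}

\begin{proposition}\label{existence}
Given $f_1,\dots,f_m\in\D_n$, there exists a labelling such that $f_1,\dots,f_m\in\LL_n$.
\end{proposition}

\begin{proof}
Let $1\le k\le n-1$ and let $c_1,c_2,\dots$ be finitely many $k$-chains. Let $M$ be the set of the points near which $\bigcup_i\spt(c_i)$ is a $k$-dimensional $C^2$ submanifold. We apply Proposition \ref{label map} and set $M_F=\lambda^{-1}(F)$. Each $c_i$ is the sum of the finitely many chains $c_i|_{M_F}$. Let ${\mathcal L}_k$ consist of the pairs
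$$
\bigl(g(c_i|_{M_F}),\,gF\bigr),\qquad g\in\E,
$$
together with the polyhedral pairs of Definition \ref{coherent}.

We check condition {\it iii)}, which is clear for two polyhedral pairs. Assume that $Y=gM_F\cap M_{F'}$ has dimension $k$. By (D3), some point $gx\in Y$ is interior to $Y$ relative to both $gM$ and $M$. Then $(g,x)\in R$, and property {\it b)} gives $gF=F'$. In the same way, if $M_F$ meets a $k$-dimensional flat $L$ in dimension $k$, then $M$ coincides with $L$ near some point of $M_F$, and $F=L$ by {\it c)}. Up to a motion these are all the cases, so ${\mathcal L}_k$ is coherent.

We carry out this construction for $k=n-1$, with the chains $\partial f_i$. We repeat it for $k=n-2$, with the finitely many boundaries $\partial(c_i|_{M_F})$ just obtained, and so on. For $k=0$ all chains are polyhedral, and we take only the polyhedral pairs. The resulting families form a labelling with the required property.
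\end{proof}

\subsection{The semialgebraic case}

\begin{proposition}\label{semialgebraic}
In the structure of semialgebraic sets there exists a labelling with $\LL_n=\D_n$.
\end{proposition}

\begin{proof}
Let $V\subset\R^n$ be an irreducible algebraic set of dimension $k\le n-1$. Its stabilizer $H$ is a closed semialgebraic subgroup of $\E$, so the identity component $H^0$ has finite index in $H$. The orbits of the points of $V$ lie in $V$. By Lemma \ref{flat orbit}, the flats in $\M(H^0)$ have dimension at most $k$.

As $H^0$ is normal, the $H$-orbit of one of these flats is a finite subset of $\M(H^0)$. Its barycentre $F_V$ is an $H$-invariant flat of dimension at most $k$. If $V$ is a flat we take instead $F_V=V$. We make this choice for one $V$ in each congruence class, and set $F_{gV}=gF_V$.

Let ${\mathcal L}_k$ consist of the pairs $(c,F_V)$ with $\dim V=k$ and $\spt(c)\sub V$. Two distinct irreducible sets of dimension $k$ meet in smaller dimension, so this family is coherent. A semialgebraic set and its Zariski closure have the same dimension \cite[Section 2.8]{BCR}. Hence $\LL_k=\D_k$ for every $k$.
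\end{proof}

\section{Extension results I: definable sets}\label{sec ext I}

\noindent{\em Proof of Theorem \ref{thm straightening}.}
By Proposition \ref{existence} there exists a labelling such that $\LL_n$ contains $\one_{A_1},\dots,\one_{A_m}$, and hence ${\bf M}$. In the semialgebraic case we use Proposition \ref{semialgebraic} instead.

Let $f\in\LL_n$. As $z$ and $\psi$ are chain maps, $\psi z(\partial f)$ is an $(n-1)$-cycle of $T$. By Proposition \ref{homology of T} there exists a unique $\rho(f)\in\PP_n$ such that
$$
z(\partial\rho(f))=\psi z(\partial f).
$$
All the maps involved are equivariant homomorphisms, and so is $\rho$. If $f\in\PP_n$, then $z(\partial f)$ lies in $C_{n-1}(T)$, where $\psi$ is the identity. Hence $\rho(f)=f$. \qed

\bigskip

\noindent{\em Proof of Theorem \ref{thm dissection}.}
Let $A_i$ be the pieces and $g_i\in G$ the motions which transform $P$ into $Q$. A definable set with empty interior has measure zero, so in $\D$ we have
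$$
\one_Q-\one_P=\sum_i(g_i\one_{A_i}-\one_{A_i}).
$$
Applying $\rho$ and setting $p_i=\rho(\one_{A_i})\in\PP$, we get $\one_Q-\one_P=\sum_i(g_ip_i-p_i)$. The conclusion follows from Theorem \ref{Zylev}. \qed

\bigskip

\noindent{\em Proof of Theorem \ref{thm extension}.}
We regard the valuation as a $G$-invariant homomorphism $\sigma$ on $\PP$. Let ${\bf N}\sub\D$ be generated by the elements $gf-f$, with $g\in G$ and $f\in\D$. If $p\in\PP\cap{\bf N}$, then $p=\sum_i(g_if_i-f_i)$ for finitely many $g_i\in G$ and $f_i\in\D$. Taking $\rho$ defined on all the $f_i$'s, we obtain
$$
\sigma(p)=\sigma(\rho(p))=\sum_i\bigl(\sigma(g_i\rho(f_i))-\sigma(\rho(f_i))\bigr)=0.
$$
Hence $\sigma$ defines a homomorphism on the subgroup $(\PP+{\bf N})/{\bf N}$ of $\D/{\bf N}$. Its target is divisible, so it extends to $\D/{\bf N}$. This gives a $G$-invariant homomorphism $\tilde\sigma$ on $\D$, and $A\mapsto\tilde\sigma(\one_A)$ is the required valuation. \qed

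\begin{remark}{\rm
In the semialgebraic case we may simply take $\tilde\sigma=\sigma\circ\rho$, for any target group. Equivalently, the scissors congruence group of polytopes is a direct summand of that of semialgebraic sets, for every $G$.}
\end{remark}

\section{Extension results II: convex functions}\label{sec ext II}

As in \cite{CC}, a map $\mu$ on $\C^n_{\rm pl}$ or on $\C^n_{\rm def}$ is a valuation if it vanishes on the constant function $\infty$ and
$$
\mu(\max\{u,v\})+\mu(\min\{u,v\})=\mu(u)+\mu(v)
$$
whenever $\min\{u,v\}$ is convex. It is simple if $\mu(u)=0$ when $\dom(u)$ has empty interior. It is rigid motion invariant if $\mu(u\circ g)=\mu(u)$ for every $g\in\E$. We denote by $I_P$ the function equal to $0$ on $P$ and to $\infty$ elsewhere, and we let $\E$ act on the first $n$ coordinates of $\R^{n+1}$.

\bigskip

\noindent{\em Proof of Theorem \ref{thm functions}.}
Let $\mu$ be the given valuation on $\C^n_{\rm pl}$. Let ${\bf A}$ be the group generated by the functions $\one_{\epi(u)}$, $u\in\C^n_{\rm pl}$, modulo equality almost everywhere in $\R^{n+1}$. We first show that
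$$
\bar\mu(\one_{\epi(u)})=\mu(u)
$$
defines a homomorphism on ${\bf A}$.

Given $u\in\C^n_{\rm pl}$, we cut its domain by hyperplanes, one at a time, into polytopes $P_i$ on which $u$ agrees with affine functions $w_i$. As $\mu$ is simple, $\mu(u)=\sum_i\mu(w_i+I_{P_i})$ (compare \cite[Section 7]{CC}). The same decomposition holds for $\one_{\epi(u)}$. It is then enough to consider a relation of the form
$$
\sum_im_i\one_{\epi(w_i+I_{P_i})}=0\quad\mbox{a.e.},\qquad m_i\in\Z.
$$
For almost every $x\in\R^n$, distinct functions among the $w_i$'s take distinct values at $x$. Looking at the jumps along the vertical line over $x$, we find that for every affine function $w$
$$
\sum_{i\,:\,w_i=w}m_i\one_{P_i}=0\quad\mbox{a.e. in $\R^n$.}
$$
The map $P\mapsto\mu(w+I_P)$ is a simple valuation on polytopes. By section \ref{subsec polytopes} we get $\sum_im_i\mu(w_i+I_{P_i})=0$. Thus $\bar\mu$ is well defined, and it is clearly invariant under $\E$.

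The group ${\bf A}$ contains $\one_K$ for every polytope $K\subset\R^{n+1}$: one adds the epigraphs over the lower facets of $K$ and subtracts those over the upper facets. Hence $K\mapsto\bar\mu(\one_K)$ is an $\E$-invariant simple valuation in $\R^{n+1}$, and $P\mapsto\mu(I_P)$ is one in $\R^n$. Let $\sigma$ and $\tau$ be the invariant homomorphisms which extend them, given by the proof of Theorem \ref{thm extension}. For $u\in\C^n_{\rm def}$ we set
$$
\tilde\mu(u)=\tau\bigl(\one_{\dom(u)}\bigr)+\sigma\bigl(\one_{\epi(u)}-\one_{\dom(u)\times[0,\infty)}\bigr).
$$
Both arguments have bounded support, because $u$ is coercive and bounded on its domain.

Maximum and minimum of functions correspond to intersection and union, both for domains and for epigraphs. Hence $\tilde\mu$ is a valuation. It is simple and invariant by construction. Finally, for $u\in\C^n_{\rm pl}$,
$$
\tilde\mu(u)=\mu(I_{\dom(u)})+\bigl(\mu(u)-\mu(I_{\dom(u)})\bigr)=\mu(u),
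$$
so that $\tilde\mu$ extends $\mu$. \qed

\section{Dissections in hyperbolic space}\label{sec hyperbolic}

Let $n\ge2$. We use the Klein model, in which hyperbolic space ${\bf H}^n$ is the open unit ball. Its isometries are the projective maps preserving the closed ball $B$, and they form a semialgebraic group. Definability is understood in this model.

\begin{theorem}
If two compact polyhedra of ${\bf H}^n$ are equidecomposable by isometries with definable pieces, then they are equidecomposable by isometries with polytopal pieces.
\end{theorem}

\begin{proof}
We consider only chains supported in $B$, and we call flat any non-empty intersection of $B$ with an affine subspace. Thus a flat is an ideal point, or the closure of a totally geodesic subspace. As $B$ is convex, section \ref{sec labels} and Proposition \ref{homology of T} hold with the same proofs. We have to supply the two places where section \ref{sec flats} was used.

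\medskip

{\em Fixed subcomplexes.} We show that $T^H$ is contractible for every non-trivial group $H$ with a proper invariant flat.
\begin{itemize}
\item Assume that $H$ fixes a point $o\in{\bf H}^n$. The set $A$ of its fixed points in $B$ is a proper flat. Every invariant flat meets $A$, since it is either an ideal fixed point or it has a unique point nearest to $o$. We conclude as in Lemma \ref{fixed complex}.
\item Assume that $H$ fixes an ideal point but no point of ${\bf H}^n$. Then it fixes at most two ideal points, as three of them span a triangle whose centre would be fixed. Every invariant flat of positive dimension contains each ideal fixed point $\xi$, since otherwise the foot of the perpendicular from $\xi$ would be fixed. Hence $T^H$ is a cone, whose apex is the only fixed point or the line joining the two.
\item Assume that $H$ has no fixed point in $B$. Two disjoint flats of positive dimension have a unique common perpendicular, so any two invariant flats meet. A minimal invariant flat is then contained in all the others, and $T^H$ is a cone.
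\end{itemize}
For the trivial group we use Proposition \ref{homology of T}. Therefore Proposition \ref{retraction} holds.

\medskip

{\em Labels.} Let $H$ be a connected Lie group of isometries. We define $\M(H)$ as the set of its fixed points in ${\bf H}^n$, if there are any. Otherwise $\M(H)$ has a single element: the only ideal fixed point, the line joining the two ideal fixed points, or the smallest invariant flat $F$ if there are no fixed points in $B$.

A connected Lie group of isometries without fixed points in $B$ has a totally geodesic orbit \cite{DO}. In the last case, then, $H$ is transitive on $F\cap{\bf H}^n$, and the nearest point projection gives $\dim F\le\dim\h(x)$ for every $x\in{\bf H}^n$. In the other cases the elements of $\M(H)$ have dimension at most $1$.

The proofs of Propositions \ref{label map} and \ref{existence} now apply, with the barycentre replaced by the circumcentre of a finite subset of ${\bf H}^n$.

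\medskip

Arguing as in section \ref{sec ext I}, we find that the two polyhedra have the same class in the scissors congruence group of polytopes which may have ideal vertices. For $n\ge2$ the natural map from the scissors congruence group of compact polytopes to this group is an isomorphism \cite[Theorem 2.1]{DS}. Finally, Theorem \ref{Zylev} holds for the full isometry group of ${\bf H}^n$ \cite[Chapter 1]{Sah}.
\end{proof}

\section{A dissection which changes the edge sum}\label{sec example}

We close with the example announced in the introduction. Using cylindrical coordinates $(r,\varphi,t)$ in $\R^3$, for $\ell>0$ and $0<\theta<\pi$ consider the convex body
$$
S(\ell,\theta)=\{0\le r\le1,\ 0\le\varphi\le\theta,\ 0\le t\le\ell\}.
$$
Its edge on the axis has length $\ell$ and dihedral angle $\theta$. Along every other edge, straight or circular, the dihedral angle is $\pi/2$. The sum \eqref{dehn} is therefore equal to $\ell\otimes\theta$.

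In the plane of the variables $(\varphi,t)$, the rectangles
$$
[0,1]\times[0,1]\qquad\mbox{and}\qquad[0,\pi/2]\times[0,2/\pi]
$$
have the same area, and the ratio of their bases is less than $2$. The classical sliding dissection cuts the first into three polygons which, after translations, form the second. Under cylindrical coordinates translations become screw motions about the axis, and the oblique cut becomes a piece of a helicoid.

Hence $S(1,1)$ and $S(2/\pi,\pi/2)$ are equidecomposable with three subanalytic pieces. The sum \eqref{dehn} vanishes for the second body. For the first it equals $1\otimes1$, which is not zero because $\pi$ is irrational.

By Theorem \ref{thm extension}, the Dehn invariant does extend to an invariant simple valuation on subanalytic solids. Every such extension takes the same value on these two bodies, and so none of them is given by Dehn's formula.

\end{document}
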